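\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand\C{{\mathbb C}}
\newcommand\Q{{\mathbb Q}}
\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\K{{\mathbb K}}
\newcommand\LL{{\mathbb L}}
\renewcommand\P{{\mathbb P}}
\renewcommand\O{\mathcal{O}}
\renewcommand\phi{\varphi}
\newcommand\cE{\mathcal{E}}
\newcommand\cF{\mathcal{F}}
\newcommand\cG{\mathcal{G}}
\newcommand\cP{\mathcal{P}}
\newcommand\cR{\mathcal{R}}
\newcommand\cV{\mathcal{V}}
\newcommand\cW{\mathcal{W}}
\newcommand\cY{\mathcal{Y}}
\newcommand\del{\partial}
\newcommand\eps{\varepsilon}
\newcommand\M{\mathrm{M}}
\newcommand\hhat{\hat{h}}
\newcommand\Res{\operatorname{Res}}
\newcommand\ord{\operatorname{ord}}
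\newcommand\rad{\operatorname{rad}}
\newcommand\Nm{\operatorname{Nm}}
\newcommand\dv{\operatorname{div}}
\newcommand\rank{\operatorname{rank}}

\begin{document}

\title{Preperiodic points, heights, and hyperbolicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a maximally varying family of endomorphisms of $\P^N$ with enough preperiodic marked points is parameterized by a variety of general type. The threshold depends only on $N$ and the degree. It follows that the moduli spaces of rational maps with a large marked portrait are of general type, together with all of their subvarieties, and the same holds on $\P^N$ over a Zariski open set of maps. For rational maps, we also show that these moduli spaces contain no entire curves.
\end{abstract}

\maketitle

\section{Introduction}

Fix $N\geq 1$ and $d\geq 2$. We consider {\bf algebraic families} $f:V\times\P^N\to\P^N$ of endomorphisms of degree $d$ over an irreducible complex variety $V$. Only the birational class of $V$ will matter. We therefore regard $f$ as a single endomorphism over $K=\C(V)$, and a {\bf marked point} as an element of $\P^N(K)$. Let $\M=\M_d^N$ be the affine moduli space of conjugacy classes \cite{Levy}, and write $[f]$ for the class of $f$. The family has {\bf maximal variation} if the map from $V$ to $\M$ is generically finite onto its image. This article is about the constraint that preperiodic marked points place on the geometry of $V$.

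\subsection{General type}
A non-isotrivial family of rational maps has only finitely many preperiodic marked points. This is a theorem of Baker \cite{Baker}, and DeMarco gave a geometric proof in her study of stability \cite[Theorem 1.2]{DeMarco}. On $\P^N$, Gauthier and Vigny showed that these points are not Zariski dense \cite{GV}. These results treat one family at a time. The example of modular curves suggests a uniform statement: if many preperiodic points can be marked, then the base should be hyperbolic. We prove this for bases of every dimension.

\begin{theorem}\label{main}
There is an integer $D_0=D_0(N,d)$ with the following property. Let $f$ be a family of maximal variation over $V$, with $\dim V>0$. If its preperiodic marked points do not all lie on a hypersurface of degree $D_0$ in $\P^N_K$, then $V$ is of general type.
\end{theorem}

For $N=1$, the hypothesis says that there are more than $D_0$ preperiodic marked points. For $N>1$ it is not enough to count them: the family $(z^d,w^d+tz)$ over $\C(t)$ has infinitely many on the line at infinity.

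\subsection{Application to moduli spaces}
A {\bf portrait} $\cP$ is a finite set with a self-map. Let $\M[\cP]$ be the moduli space of maps $f$ together with an equivariant injection $\cP\to\P^N$ \cite{DS}.

\begin{theorem}\label{moduli}
There are an integer $m_0=m_0(N,d)$ and a dense Zariski open set $U\subset\M$, with $U=\M$ when $N=1$, such that the following holds whenever $|\cP|\geq m_0$. Every irreducible subvariety of $\M[\cP]$ of positive dimension whose image meets $U$ is of general type.
\end{theorem}

In particular, the components of $\M[\cP]$ that dominate $\M$ are of general type. For $N=1$, so is each component of the locus where a marked critical point has exact period $n\geq m_0$.

\begin{theorem}\label{brody}
Let $N=1$. If $|\cP|$ is larger than a constant depending only on $d$, then every holomorphic map from $\C$ to a projective compactification of $\M[\cP]$, whose image meets $\M[\cP]$, is constant.
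\end{theorem}

\begin{cor}\label{BL}
Assume the Bombieri--Lang conjecture: the rational points on a positive-dimensional variety of general type over a number field are never Zariski dense. Let $k$ be a number field and $n\geq m_0(1,d)$. Then, up to conjugacy, only finitely many $f\in k(z)$ of degree $d$ have a point of exact period $n$ in $\P^1(k)$.
\end{cor}

The geometry of the spaces $\M[\cP]$ for large $\cP$ is a well-known open problem; see \cite[\S10]{survey} and \cite{DS}. Blanc, Canci, and Elkies treated quadratic rational maps with a marked $n$-cycle, finding a rational surface for $n\leq5$ and a surface of general type for $n=6$ \cite{BCE}. The general results we know of concern curves. Doyle and Poonen proved that the dynatomic curves of $z^d+t$ have gonality tending to infinity \cite{DP}. Ji and Xie extended this to every non-isotrivial one-parameter family on $\P^1$, and to generic sequences of such curves in unstable one-parameter families on $\P^N$ \cite{JX}. Uniform bounds over function fields of curves are due to Looper for polynomials \cite{Looper}, and to Looper and Yap for abelian varieties \cite{LY}. Lower bounds on the genus of curves in a variety are not known to force it to be of general type. The closest analog of Theorem \ref{moduli} is Brunebarbe's theorem on moduli spaces of abelian varieties with a large full level structure \cite{Brunebarbe}, which is proved by Hodge theory.

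Our constants are ineffective. Corollary \ref{BL} does not bound the period $n$, so it does not imply the Morton--Silverman conjecture.

\subsection{Canonical height}
Let $V$ be smooth and projective. A class $\beta\in N_1(V)_\R$ is {\bf movable} if it is non-negative on effective divisors. Such a class defines a height $h$ on $K$. Let $h(f)$ be the height of the coefficient vector of $f$, and let $h_{\min}(f)$ be its infimum over all choices of coordinates on $\P^N_K$. Let $\hhat(R)$ be the canonical height of the critical divisor $R$ of $f$. These are defined in Section \ref{heights}. Finally, put
$$\gamma(V,\beta)=\sup\{\beta\cdot c_1(\mathcal A):\ \mathcal A\subset\Omega^1_V\mbox{ a coherent subsheaf}\}\ \geq 0.$$
For a curve of genus $g$ and its fundamental class, this is $\max\{0,2g-2\}$. Theorem \ref{main} comes from the following inequality.

\begin{theorem}\label{inequality}
Given $N$, $d$, $n$, and $c\geq0$, there exist $\eps>0$ and $D_0$ with the following property. Let $V$ be smooth and projective of dimension $n$, and let $f$ be a family over $V$ whose preperiodic marked points do not all lie on a hypersurface of degree $D_0$. Then, for every movable class $\beta$,
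$$\gamma(V,\beta)\ \geq\ \eps\,h_{\min}(f)+c\,\hhat(R).$$
\end{theorem}

\subsection{Idea of the proof of Theorem \ref{inequality}}
We pass to an ultralimit of counterexamples, normalized by $h(f)=1$. The preperiodic marked points become Zariski dense and equidistribute (Section \ref{heights}).

The first ingredient is differentiation along $V$. The bound on $\gamma$ shows that the derivatives of preperiodic points have bounded height. They therefore span an invariant distribution along which $f$ has no expansion, and in the transverse directions the family is stable. This gives $\hhat(R)=0$ (Section \ref{derivatives}).

The second ingredient is the function $u=(J\circ F)/J^d$, where $J$ is the Jacobian of a homogeneous lift $F$ of $f$. When $\hhat(R)=0$, the ratio of two values of $u$ at preperiodic points has almost no distinct zeros or poles (Section \ref{degenerate}). A unit equation forces this ratio to have height zero, and a rigidity argument then shows that $f$ has height zero (Section \ref{proof}). No classification of stable families is needed.

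Several ideas are borrowed. The limit field is a globally valued field in the sense of \cite{BDHS}, and ultrafilter degenerations of rational maps appear in \cite{FG}. The equidistribution argument is Yuan's \cite{Yuan}, made uniform in $V$. Differentiating rational points is the method of Manin and Buium \cite{Buium}. Lemma \ref{periodic} uses a form of Temkin's norm on differentials \cite{Temkin}, and Lemma \ref{unit equation} is a limiting version of the Brownawell--Masser theorem \cite{BM}. The passage from subsheaves of $\Omega^1_V$ to general type follows Campana and P\u aun \cite{CP}.

\section{Heights and equidistribution}\label{heights}

In this section we set up heights for a movable class and construct the limit field. The letter $C$ denotes a constant that may change from line to line.

\subsection{Intersection numbers}
Let $V$ be smooth and projective, and let $\beta$ be movable. Identify each prime divisor $v$ of $V$ with its normalized valuation, and give it the weight $n_v=\beta\cdot v\geq0$. The product formula holds, so
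$$h(a_0:\dots:a_m)=-\sum_v n_v\min_j v(a_j)$$
is a height on $\P^m(K)$, and it extends to $\overline K$. We write $h(a)=h(1:a)$. For $a\neq0$, let $\rad(a)$ be the sum of the $n_v$ with $v(a)\neq0$. Thus $\rad(a)\leq2h(a)$.

Let $Y$ be a $K$-variety of dimension $e$. A rational map $\Phi$ from $Y$ to a projective space defines a base-point-free class, also denoted by $\Phi$, on a suitable projective model $\pi:\cY\to V$. We call a non-negative rational combination $A$ of such classes {\bf mobile}. Its height function $h_A$ is defined by linearity from $h_\Phi(P)=h(\Phi(P))$. For mobile classes, put
$$\langle A_0\cdots A_e\rangle=\beta\cdot\pi_*(A_0\cdots A_e)\geq0,$$
and write $(A_1\cdots A_e)$ for the intersection number on the generic fiber. Subsets of codimension 2 in $V$ do not affect these numbers, and we discard them freely.

\subsection{Dynamical heights}
Let $F=(F_0,\dots,F_N)$ be a homogeneous lift of $f$, with coefficients $a_\iota$. Its resultant $\Res$ has degree $e_0=(N+1)d^N$ in the $a_\iota$. For a valuation $w$, put
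$$s(w)=w(\Res)-e_0\min_\iota w(a_\iota)\geq0,\qquad\mbox{so that}\qquad\sum_vn_v\,s(v)=e_0\,h(f).$$
If $F$ is scaled so that $\min w(a_\iota)=0$, then the usual property of the resultant gives
\begin{equation}\label{resultant}
0\leq\min_jw(F_j(X))-d\min_jw(X_j)\leq s(w).
\end{equation}
In particular, every preperiodic $P\in\P^N(\overline K)$ satisfies $h(P)\leq Ch(f)$, with $C=C(N,d)$.

Let $L_\ell$ be $d^{-\ell}$ times the class of the map $f^\ell$. For a rational map $\Phi$ on $\P^N_K$, put $h_\ell(\Phi)=\langle L_\ell^N\Phi\rangle$. For a prime divisor $D\subset\P^N_K$, let $h_\ell(D)$ be $\langle L_\ell^N\rangle$ computed on $D$, and extend this linearly. Then $h_0(D)$ is the height of the coefficient vector of an equation for $D$. Likewise, $h_0(\Phi)$ is the height of the joint coefficient vector of coprime forms defining $\Phi$; their degree is $\deg\Phi$. The projection formula gives
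$$h_{\ell+1}(\Phi\circ f)=h_\ell(\Phi),\qquad h_{\ell+1}(f^*D)=h_\ell(D),\qquad h_\ell(f_*D)=d^Nh_{\ell+1}(D).$$

By \eqref{resultant}, $d^{\ell+1}(L_{\ell+1}-L_\ell)$ is the pullback of a class on $V$ of degree $h(f)$, minus a divisor lying between $0$ and $\pi^*\sum s(v)v$. Replacing the $N$ factors $L_\ell$ one at a time shows that $h_\ell$ converges to a limit $\hhat$, and that
\begin{equation}\label{telescope}
|\hhat(\Phi)-h_\ell(\Phi)|\leq Cd^{-\ell}h(f)\deg\Phi,\qquad|\hhat(D)-h_\ell(D)|\leq Cd^{-\ell}h(f)\deg D
\end{equation}
for effective $D$, with $C=C(N,d)$. The number $\hhat(R)$ is independent of coordinates, and it is at most $Ch(f)$.

We also need the local form of $h_\ell$. Let $x=(x_1,\dots,x_N)$ be affine coordinates, and put $y=f^\ell(x)$. The field $K(y)$ has a product formula, given by the Gauss valuations over the $v$ with weights $n_v$, and the valuations $\ord_D$ with weights $h_0(D)$. The resulting height on $\overline{K(y)}$ restricts to $h_\ell$ on $K(x)$, and we denote it by $h_\ell$ as well. Let $\mu_{v,\ell}$ be the probability measure on the extensions to $K(x)$ of the Gauss valuation of $K(y)$ over $v$, weighted by local degree. Then
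\begin{equation}\label{local}
h_\ell(\phi_0:\dots:\phi_m)=-\sum_vn_v\int\min_jw(\phi_j)\,d\mu_{v,\ell}(w)-\sum_Dh_\ell(D)\min_j\ord_D\phi_j .
\end{equation}
Thus the zero divisor of a rational function $\phi$ has canonical height at most $\hhat(\phi)$. Define $\Nm_k\phi$ by requiring $(\Nm_k\phi)\circ f^k$ to be the norm of $\phi$ from $K(x)$ to $K(f^k(x))$. Since conjugates have equal height,
\begin{equation}\label{norm}
\hhat(\Nm_k\phi)\leq d^{Nk}\,\hhat(\phi).
\end{equation}

\subsection{The limit field}\label{setting}
From here until the end of Section \ref{proof}, we fix a sequence $(V_i,\beta_i,f_i,\Sigma_i)$ with $h(f_i)=1$. Here $\Sigma_i$ is an $f_i$-invariant set of preperiodic points over $K_i=\C(V_i)$ that lies on no hypersurface of degree $i$. Fix a nonprincipal ultrafilter. Limits in $i$, and the phrase ``almost all $i$'', refer to it.

Let $\K$ be the subfield of the ultraproduct of the $K_i$ formed by the sequences of bounded height. An algebraic object over $\K$ is represented by a sequence of objects over the $K_i$. Its heights and intersection numbers are bounded in $i$, and we use the same symbols for their limits. We define $\rad$ on $\K^*$ in the same way. The elements of height zero form a subfield $\K_0$, which is algebraically closed in $\K$. Because \eqref{telescope} is uniform, the limits in $i$ and $\ell$ commute.

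The $f_i$ define an endomorphism $f$ over $\K$. The ultraproduct $\Sigma$ of the $\Sigma_i$ is an invariant, Zariski dense subset of $\P^N(\K)$, and $h\leq C$ on $\Sigma$. A {\bf very general} point of a $\K$-variety is one outside a countable union of proper closed subsets. Ultraproducts are countably saturated. So a Zariski dense set of $\K$-points that is itself an ultraproduct of sets, such as $\Sigma$, contains very general points.

\begin{lemma}\label{frame}
Suppose $[f]\in\M(\K_0)$. Choose coordinates whose standard projective frame consists of $N+2$ points of $\Sigma$. Then $h(f)=0$ in these coordinates.
\end{lemma}

\proof
Over $\overline\K$, the map $f$ is conjugate to a map $f_0$ with coefficients in $\overline{\K_0}$. Represent the conjugacy by a sequence over the fields $\overline{K_i}$. In the coordinates of $f_0$, the points of $\Sigma$ have height at most $Ch(f_0)=0$. The matrix taking the chosen frame to the standard one therefore has height zero, and so does the conjugate of $f_0$ by this matrix.
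\qed

\subsection{Equidistribution}
The following is a uniform version of the inequalities of Siu and Zhang.

\begin{lemma}\label{siu}
Let $Y$ be a geometrically irreducible $\K$-variety of dimension $e\geq1$, let $A$ and $A'$ be mobile classes, and let $\lambda\in\R$. Assume either that $A'=0$, or that $\lambda\geq0$ and $A'$ is given by a nonconstant map. If
$$\langle A^{e+1}\rangle+(e+1)\lambda(A^e)>(e+1)\big(\langle A^eA'\rangle+e\lambda(A^{e-1}A')\big),$$
then $h_{A'}(P)\leq h_A(P)+\lambda$ for very general $P\in Y(\K)$.
\end{lemma}

\proof
Add to $A$ small multiples of $A'$ and of an embedding; at the end we let these multiples tend to $0$ along a sequence. After rescaling, we may assume that $A$ embeds $Y$ in $\P^m$, and that $A'$ is base-point-free on the closure $\cY\subset\P^m\times V$. Here we work at a fixed index $i$.

The family $\cY$ is flat over $V$ in codimension 1. Let $q$ exceed a bound depending only on the Hilbert polynomial of $Y$. Then $\cV_q=\pi_*\O_\cY(q)$ is a vector bundle generated by the forms of degree $q$, and the higher direct images vanish. By \cite{KM}, its degree $\beta\cdot c_1(\cV_q)$ is a polynomial in $q$ of degree at most $e+1$, with top term $\langle A^{e+1}\rangle q^{e+1}/(e+1)!$. Each value of this polynomial is the height of a graded piece of the ideal of $Y$, and so is bounded in $i$. Hence all of its coefficients are bounded in $i$. The rank of $\cV_q$ is $(A^e)q^e/e!+O(q^{e-1})$.

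If $A'=0$, put $\cW=\cV_q$. Otherwise, choose $q$ general members of the linear system $A'$. By Bertini's theorem they are reduced, and their components dominate $V$. The previous paragraph applies to them and gives $q$ bundles of the same rank and degree. The top terms of the rank and degree are $(A^{e-1}A')q^{e-1}/(e-1)!$ and $\langle A^eA'\rangle q^e/e!$. Let $\cW$ be the kernel of the restriction map from $\cV_q$ to the direct sum of these bundles. The sum is globally generated, so its degree bounds the degree of any subsheaf.

In both cases, the hypothesis now gives a single $q$ for which
$$\deg\cW+q\lambda\rank\cW>0$$
for almost all $i$. Choose a subsheaf $\cW'\subset\cW$ of least rank satisfying the same inequality. Every torsion-free quotient of $\cW'$ of rank one then has degree greater than $-q\lambda$. On the normalization of $\cY$, the sections of $\cW$ are sections of $qA-qA'$. Fix a nonzero element $G_i$ of the generic fiber of $\cW'$. If $P_i$ is a smooth point with $G_i(P_i)\neq0$, then evaluation is a nonzero map $\cW'\to P_i^*(qA-qA')$. Therefore $h_A(P_i)-h_{A'}(P_i)>-\lambda$. The $G_i$ define a form of degree $q$ over the ultraproduct, and its zeros in $Y(\K)$ are not Zariski dense.
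\qed

\begin{prop}\label{equi}
Let $\Phi$ be a rational map from $\P^N_\K$ to a projective space. Then $h(\Phi(P))=\hhat(\Phi)$ for very general $P\in\Sigma$.
\end{prop}

\proof
We may assume that $\Phi$ is nonconstant. We have $\langle L_\ell^{N+1}\rangle=0$ and $(L_\ell^N)=1$, and $h_{L_\ell}\leq Cd^{-\ell}$ on $\Sigma$. Let $\eps>0$ be small and rational. Apply Lemma \ref{siu} to the pairs $(A,A')=(L_\ell+\eps\Phi,0)$ and $(L_\ell,\eps\Phi)$. For very general $P\in\Sigma$, this gives
$$\frac{\eps\,h_\ell(\Phi)}{(1+\eps\deg\Phi)^N}-Cd^{-\ell}\ \leq\ \eps\,h(\Phi(P))\ \leq\ \frac{\eps\,h_\ell(\Phi)}{1-N\eps\deg\Phi}+Cd^{-\ell}.$$
Let $\ell\to\infty$, divide by $\eps$, and let $\eps\to0$.
\qed

\section{Derivatives and the critical height}\label{derivatives}

The goal of this section is to prove that $\hhat(R)=0$ when $\gamma(V_i,\beta_i)$ is bounded.

\subsection{Linear vector fields}
Put $\cR=\K[X_0,\dots,X_N]$, and let $\dot F$ be an $(N+1)$-tuple of forms of degree $d$. We grade $\cR\oplus\cR^{N+1}$ by giving $(b,\xi)$ degree $e$ when $\deg b=e$ and $\deg\xi=e+1$. Define
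$$\tau(b,\xi)=(b,\ DF\cdot\xi+b\dot F).$$
Let $\cE$ be the module of solutions of a system of homogeneous linear equations with coefficients in $\cR$. Write $F^*\cE$ for the module generated by the pairs $(b\circ F,\xi\circ F)$ with $(b,\xi)\in\cE$. Since $\cR$ is free over $\K[F_0,\dots,F_N]$, this is also the module of solutions of the equations composed with $F$. We say that $\cE$ is {\bf invariant} if $\tau(\cE)\subset F^*\cE$.

\begin{lemma}\label{linear}
If $\cE$ is invariant and has an element with $b\neq0$, then it contains $(1,AX)$ for some matrix $A$ over $\K$.
\end{lemma}

\proof
The first components of the elements of $\cE$ form a nonzero homogeneous ideal $I$. By invariance, $I$ is contained in the ideal generated by $I\circ F$. The least degree $e$ occurring in $I$ thus satisfies $e\geq de$, so $e=0$.
\qed

\subsection{An invariant distribution}
The tuple $\dot F$ induces a section $\dot f$ of $f^*T_{\P^N}$, and $\tau$ induces a map $\O\oplus T_{\P^N}\to f^*(\O\oplus T_{\P^N})$.

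\begin{prop}\label{distribution}
Suppose that each point $P$ of each $\Sigma_i$ is assigned a tangent vector $\dot P$, in such a way that the vector at $f(P)$ is $Df\cdot\dot P+\dot f(P)$. Suppose also that the coordinates of $\dot P$ have uniformly bounded height, as $P$ ranges over the points of $\Sigma$ in the affine chart. Then there is a saturated subsheaf $\cF\subset\O\oplus T_{\P^N}$ such that:
\begin{enumerate}
\item $\tau(\cF)\subset f^*\cF$;
\item $\cF$ has a global section of the form $(1,\xi)$; and
\item the divisor $R_\cF$ of the map $\det\tau:\det\cF\to f^*\det\cF$ satisfies $\hhat(R_\cF)=0$.
\end{enumerate}
\end{prop}

\proof
Take the Zariski closure of the set of pairs $(P,\dot P)$ in the affine chart, and consider its components $W$ that dominate $\P^N$. They have dense rational points, so they are geometrically irreducible. Let $\cF$ be the saturated subsheaf whose generic fiber is spanned by the vectors $(1,\xi)$, with $\xi$ in the generic fiber of some $W$. Since $\Sigma$ is invariant, we have (1). Lemma \ref{linear}, applied to the module of pairs that project into $\cF$, gives (2).

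Fix $k\geq1$, and write $\tau^k(1,\xi)=(1,\xi^{(k)})$ over the point $f^k(x)$. On one of the components $W$, consider the map $\Psi=(1:\xi:\xi^{(k)})$. Its height at the pairs $(P,\dot P)$ is bounded by a constant $C_1$ {\em independent of $k$}. Let $e$ and $\Delta$ be the dimension and degree of the generic fiber of $W\to\P^N$. As $\xi^{(k)}$ is an affine function of $\xi$, we have $(L_\ell^N\Psi^e)=\Delta$. Apply Lemma \ref{siu} on $W$, with $A=L_\ell+\eps\Psi$ and $A'=0$:
$$Cd^{-\ell}+\eps C_1\ \geq\ \frac{\langle A^{N+e+1}\rangle}{(N+e+1)(A^{N+e})}\ \geq\ \frac{\eps\,\langle L_\ell^N\Psi^{e+1}\rangle}{(e+1)\Delta+O_k(\eps)}.$$
The implied constant does not depend on $\ell$. Hence
$$\limsup_{\ell\to\infty}\ \langle L_\ell^N\Psi^{e+1}\rangle\leq(e+1)\Delta C_1.$$

Now fix a large $\ell$ and work at an index $i$. Cut $W_i$ by $e$ general hyperplanes, with coefficients in $\C$, pulled back by $\Psi$. This gives $\Delta$ points $\xi$ of the generic fiber, defined over $\overline{K_i(x)}$. The sum of their heights $h_\ell(\Psi(\xi))$ is at most $\langle L_\ell^N\Psi^{e+1}\rangle$. As the hyperplanes vary, the points obtained are Zariski dense in the generic fiber. Doing this for each $W$, we find, for almost all $i$, a basis of the generic fiber of $\cF_i$ consisting of vectors $(1,\xi)$ with $h_\ell(1:\xi:\xi^{(k)})\leq C_2$. The constant $C_2$ is independent of $k$ and $\ell$.

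Choose a subset of the $N+1$ coordinates that trivializes $\cF$ generically, and let $j_k\in\K(x)$ be the determinant of $\tau^k$ in this trivialization. It is the ratio of two determinants, formed from the basis above and from its image. So $\hhat(j_k)\leq C_3$ for all $k$. On the other hand, there is a fixed divisor $\Gamma=\Gamma_+-\Gamma_-$, with $\Gamma_\pm$ effective, such that
$$\dv j_k=\sum_{a=0}^{k-1}(f^a)^*R_\cF+(f^k)^*\Gamma-\Gamma.$$
It follows that $k\,\hhat(R_\cF)\leq C_3+\hhat(\Gamma_++\Gamma_-)$ for all $k$, which proves (3).
\qed

\subsection{Derivations of the base}
The next lemma concerns a single pair $(V,\beta)$. It is the only place where the definition of $\gamma$ is used.

\begin{lemma}\label{forms}
Let $T$ be a reduced divisor and $E$ an effective divisor on $V$. Let $\eta_0,\dots,\eta_r$ be sections, in codimension 1, of $\Omega^1_V(\log T)\otimes\O(E)$. Suppose that $\eta_1,\dots,\eta_r$ are independent over $K$, and that $\eta_0=\sum b_j\eta_j$. Then
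$$h(b_j)\leq\gamma(V,\beta)+\beta\cdot T+r\,\beta\cdot E.$$
\end{lemma}

\proof
Let $\mathcal A\subset\Omega^1_V(\log T)$ be the saturated subsheaf generically spanned by the $\eta_j$. Its intersection with $\Omega^1_V$ has colength at most one along each component of $T$, so $\deg\mathcal A\leq\gamma+\beta\cdot T$. By Cramer's rule, $b_j$ is a ratio of two sections of $\det\mathcal A\otimes\O(rE)$.
\qed

\begin{prop}\label{critical}
If the $V_i$ have a fixed dimension $n$ and $\gamma(V_i,\beta_i)$ is bounded, then $\hhat(R)=0$.
\end{prop}

\proof
Choose $t_1,\dots,t_r\in\K$ whose representatives are algebraically independent over $\C$ for almost all $i$, with $r$ as large as possible. Complete them to a transcendence basis $t_1,\dots,t_n$ of $K_i$, and put $\del_j=\del/\del t_j$. Every $a\in\K$ is algebraic over $\C(t_1,\dots,t_r)$ for almost all $i$. So $\del_ja=0$ for $j>r$. For $j\leq r$, apply Lemma \ref{forms} to $da,dt_1,\dots,dt_r$, with $E$ twice the sum of the polar divisors. This gives $h(\del_ja)\leq C(1+h(a))$. Thus each $\del_j$ is a derivation of $\K$, and Proposition \ref{distribution} applies with $\dot P=\del_jP$ and $\dot F=\del_jF$. We obtain sheaves $\cF_j$ with sections $(1,\xi_j)$.

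We claim that, for almost all $i$, every prime component $D$ of $R_i$ satisfies
\begin{equation}\label{claim}
\hhat(D)\leq\sum_j\hhat(R_{\cF_{j,i}}).
\end{equation}
Letting $i\to\infty$ will finish the proof. We drop $i$ from the notation. If some $f^\ell(D)$, with $\ell\geq0$, is a component of some $R_{\cF_j}$, then $D\leq(f^\ell)^*R_{\cF_j}$ and \eqref{claim} holds. Assume that this never happens.

Let $\Lambda\subset V$ be a dense Zariski open set on which $f$ and the $\xi_j$ are regular and the $t_j$ are local coordinates. Identifying $(b,\xi)$ with $b\del_j+\xi$ makes $\cF_j$ a distribution on $\Lambda\times\P^N$. The map $\tau$ becomes the differential of $(t,z)\mapsto(t,f_t(z))$. Let $\mathcal D_\ell\subset\Lambda\times\P^N$ be the hypersurface defined by $f^\ell(D)$. By our assumption, the differential maps $\cF_j$ isomorphically onto $\cF_j$ at a general point of each $\mathcal D_\ell$. At a general point of the critical hypersurface $\mathcal D_0$, the whole image of the differential is tangent to $\mathcal D_1$. So $\cF_j$ is tangent to $\mathcal D_1$, and by induction to $\mathcal D_\ell$ for all $\ell\geq1$.

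The vector fields $\del_j+\xi_j$ flow by projective transformations. Over a small polydisk centered at $t_0\in\Lambda$, we follow these flows one after another. This gives holomorphic matrices $M_t$, independent of $\ell$, such that $\mathcal D_{\ell,t}=M_t(\mathcal D_{\ell,t_0})$. The volume of $f^\ell_*\mathcal D_0$ over a smaller polydisk is therefore $O(\deg f^\ell_*D)=O(d^{(N-1)\ell})$. Hence $\hat T^N\wedge[\mathcal D_0]=0$ over $\Lambda$, where $\hat T$ is the fibered Green current.

Let $\omega$ be a K\"ahler form in an ample class on $V$. Gauthier and Vigny proved that the canonical height of $D$ for the class $\omega^{n-1}$ equals the integral of $\hat T^N\wedge[\mathcal D_0]\wedge\omega^{n-1}$ over $\Lambda\times\P^N$ \cite[Theorem B]{GV}. So this height vanishes. On effective divisors, $\beta$ is bounded by a multiple of $\omega^{n-1}$. Thus $\hhat(D)=0$, and \eqref{claim} follows.
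\qed

\section{The Jacobian at degenerate parameters}\label{degenerate}

Throughout this section we assume that $\hhat(R)=0$. Put $J=\det DF$ and
$$u=\frac{J\circ F}{J^d}\in\K(x).$$
This function does not depend on the scaling of $F$. Its divisor is $f^*R-dR$, so its zeros and poles have canonical height zero. We will prove the following.

\begin{prop}\label{units}
For very general $P,Q\in\Sigma$, we have $\rad\big(u(P)/u(Q)\big)=0$.
\end{prop}

We begin with an estimate that will be used twice.

\begin{lemma}\label{mixing}
There are $c_k\in\K^*$ with $\hhat(c_k\Nm_ku)\leq Cd^{(N-1)k}$ for all $k\geq1$.
\end{lemma}

\proof
Write $\Nm_ku=\phi/\psi$, where $\phi$ and $\psi$ are coprime forms. Their divisors are bounded by $f^k_*f^*R$ and $d\,f^k_*R$. So they have degree $e\leq Cd^{(N-1)k}$ and canonical height zero. By \eqref{telescope}, the coefficient vectors of $\phi$ and $\psi$ have height at most $Ce$. Rescale each form so that one of its coefficients is $1$. This multiplies the quotient by a constant $c_k$ and gives $h_0(c_k\Nm_ku)\leq Ce$. Apply \eqref{telescope} again.
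\qed

\subsection{Good reduction}

\begin{lemma}\label{good}
For very general $P\in\Sigma$, we have $\lim_i\sum_{s(v)=0}n_v\,|v(u(P))|=0$.
\end{lemma}

\proof
Fix $\ell$. We first find an integer $b$, independent of $i$ and $v$, such that $|w(u)|\leq b\,s(v)$ on the support of $\mu_{v,\ell}$. Consider the norm of $J\circ F-ZJ^d$ under the finite flat map $F^\ell$ of affine space. It is a polynomial in $Z$ whose roots are the conjugates of $u$. Its coefficients are forms, whose own coefficients are universal polynomials in the $a_\iota$ and $\Res^{-1}$. The first and last of these forms are nonzero whenever $\Res\neq0$. Scale $F$ so that $\min v(a_\iota)=0$. Then all the forms have Gauss valuation at least $-b's(v)$ for a universal $b'$. By the Nullstellensatz, after increasing $b'$, the first and last have valuation at most $b's(v)$. The Newton polygon gives the bound with $b=2b'$.

Now let
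$$\Phi=\big(u\Res^b:\ u^{-1}\Res^b:\ (a_\iota^{be_0})_\iota\big),$$
whose degree is bounded independently of $b$. For any of our heights, $h(\Phi)-be_0$ is the weighted sum over all valuations of $\max\{0,|w(u)|-b\,s(w)\}$. For $h_\ell$, the terms over the $v$ vanish. The remaining terms of \eqref{local} add up to the $h_\ell$-height of the zeros and poles of $u$, which is at most $Cd^{-\ell}$. By \eqref{telescope} and Proposition \ref{equi}, we get $h(\Phi(P))-be_0\leq Cd^{-\ell}$. This bounds the sum in the statement, and $\ell$ is arbitrary.
\qed

\subsection{The limit measure}
Let $\LL\subset\K$ be a countable field containing the $a_\iota$ and the $c_k$. Represent each $\phi\in\LL(x)^*$ by a sequence $\phi_i$. A valuation $w$ on $K_i(x)$ with $s(w)>0$ then gives a point $(w(\phi_i)/s(w))_\phi$ of the compact metrizable space $[-\infty,\infty]^{\LL(x)^*}$. Let $\nu_\ell$ be the weak limit in $i$ of the images of the measures
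$$\sum_vn_v\,s(v)\,\mu_{v,\ell}.$$
For very general $P\in\Sigma$, define $\nu_P$ in the same way, replacing $\mu_{v,\ell}$ by the Dirac mass at $\phi\mapsto v(\phi_i(P_i))$. All of these measures have mass $e_0$. By \eqref{local},
\begin{equation}\label{tight}
\int|w(\phi)|\,d\nu_\ell(w)\leq2h_\ell(\phi),
\end{equation}
and there is a similar bound for $\nu_P$. So the measures are uniformly tight in each coordinate. They are carried by the set $\Omega$ of real valuations $w$ on $\LL(x)$ with $s(w)=1$.

\begin{lemma}\label{measure}
The $\nu_\ell$ converge weakly to a measure $\nu$, and $\nu_P=\nu$ for very general $P\in\Sigma$.
\end{lemma}

\proof
Let $\chi$ be a compactly supported, rational, piecewise linear function of finitely many coordinates $w(\phi)$. Extend $s(w)\chi(w/s(w))$ by zero where $s(w)=0$. The result is a homogeneous piecewise linear function of the valuations of finitely many elements of $\LL(x)$. It is thus a difference of two minima of rational linear forms. By \eqref{local}, $\int\chi\,d\nu_\ell$ is a fixed rational combination of the numbers $h_\ell(\Phi)$, for two tuples $\Phi$ of monomials in these elements. The integral $\int\chi\,d\nu_P$ is the same combination of the numbers $h(\Phi(P))$. Apply Proposition \ref{equi} to the countably many $\chi$, and use tightness.
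\qed

\medskip
The map $f$ acts on $\Omega$ by $(f_*w)(\phi)=w(\phi\circ f)$. It carries $\nu_{\ell+1}$ to $\nu_\ell$, so it preserves $\nu$. Let $\Omega'\subset\Omega$ be the set of valuations with values in $\frac1r\Z$ for some integer $r$. We have $f_*^{-1}(\Omega')=\Omega'$.

\subsection{Discrete valuations}

\begin{lemma}\label{periodic}
For $\nu$-almost every $w\in\Omega'$, the valuation $w$ is periodic under $f_*$.
\end{lemma}

\proof
For a transcendence basis $\phi=(\phi_1,\dots,\phi_N)$ of $\LL(x)$ over $\LL$, put
$$\Delta(\phi)=\det\big(\phi_a^{-1}\,\del\phi_a/\del x_b\big).$$

{\em Step 1: $\inf_\phi w(\Delta(\phi))>-\infty$ for $\nu$-almost every $w$.}
Let $y=f^\ell(x)$ and $\jmath_\ell=\det(\del y_a/\del x_b)$. The derivations $\del/\del y_b$ do not decrease the Gauss valuation of $K_i(y)$ over $v$. Finite extensions are tame in residue characteristic zero, so the same is true for each $w$ in the support of $\mu_{v,\ell}$. The chain rule gives
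\begin{equation}\label{tame}
w(\Delta(\phi))\geq w(\jmath_\ell)
\end{equation}
for these $w$. Taking $\phi=x$ shows that $w(\jmath_\ell)\leq-w(x_1\cdots x_N)$. On $\P^N$, the zero divisor of $\jmath_\ell$ is at most $\sum_{a<\ell}(f^a)^*R+(N+1)H_\infty$, where $H_\infty$ is the hyperplane at infinity. Adding up the zeros of $\jmath_\ell$ in \eqref{local}, we find that
$$h_\ell(\jmath_\ell)\leq h_\ell(x_1\cdots x_N)+\sum_{a=1}^\ell h_a(R)+(N+1)h_\ell(H_\infty).$$
This is bounded in $\ell$, because $\hhat(R)=0$ and \eqref{telescope} give $h_a(R)\leq Cd^{-a}$. So \eqref{tame} shows that, for any finite set of bases $\phi$,
$$\int\max\big\{0,\ \max_\phi\,(-w(\Delta(\phi)))\big\}\,d\nu_\ell\leq h_\ell(\jmath_\ell)\leq C.$$
The bound passes to $\nu$. There are only countably many $\phi$, so Step 1 follows by monotone convergence.

{\em Step 2: if $w\in\Omega'$ has this property, then $w$ restricts to a Gauss valuation on $\LL(\phi)$ for some $\phi$.}
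Choose units $\phi_1,\dots,\phi_r$ lifting a transcendence basis of the residue field of $w$ over that of $w|_\LL$. Then $w$ is the Gauss valuation on $E=\LL(\phi_1,\dots,\phi_r)$. Suppose that $r<N$. Complete these elements to a transcendence basis $\phi$, and put $\del=\del/\del\phi_N$. Since
$$\Delta(\phi_1,\dots,\phi_{N-1},\psi)=\phi_N\,\frac{\del\psi}{\psi}\,\Delta(\phi),$$
the difference $w(\del\psi)-w(\psi)$ is bounded below. So $\del$ extends continuously to the completion of $\LL(x)$, where it kills every element algebraic over $E$. But these elements are dense. Indeed, by Hensel's lemma they represent every residue class. They also include a uniformizer, since $w$ is discrete and nontrivial on $\LL$, and units congruent to $1$ have roots of all orders. Thus $\del=0$, which is absurd.

{\em Step 3.}
Let $\Omega_\phi$ be the set of $w$ that restrict to a Gauss valuation on $\LL(\phi)$. Only finitely many elements of $\Omega_\phi$ have a given restriction to $\LL$, and $f_*$ preserves this restriction. By Poincar\'e recurrence, almost every $w\in\Omega_\phi$ returns to $\Omega_\phi$ infinitely often, and so has a finite orbit. Since $\nu$ is invariant, almost every point with a finite orbit is periodic. By Steps 1 and 2, the countably many sets $\Omega_\phi$ cover almost all of $\Omega'$.
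\qed

\begin{lemma}\label{determined}
For all $k\geq1$, we have $\int_{\Omega'}\big|w(u)+d^{-Nk}w(c_k)\big|\,d\nu\leq Cd^{-k}$.
\end{lemma}

\proof
Consider the characteristic polynomial of $u$ over $\LL(f^k(x))$. The valuations of its $d^{Nk}$ roots are continuous functions of $f^k_*w$, given by the Newton polygon. For $\ell\geq k$, under $\nu_\ell$, the conditional distribution of $w(u)$ given $f^k_*w$ is uniform on these numbers, counted with multiplicity. This can be tested on bounded continuous functions, so it also holds under $\nu$.

By Lemma \ref{periodic}, $f^k_*$ is injective on a subset of full measure in $\Omega'$. There, $w(u)$ is determined by $f^k_*w$, so almost surely all the roots have the same valuation. In other words,
$$w(u)=d^{-Nk}\,(f^k_*w)(\Nm_ku)$$
almost everywhere on $\Omega'$. By the invariance of $\nu$ and \eqref{tight}, the integral in the statement is at most $2d^{-Nk}\hhat(c_k\Nm_ku)$. Now use Lemma \ref{mixing}.
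\qed

\subsection{Proof of Proposition \ref{units}}
We bound the total weight $\sum n_v$ of the places where $v(u(P))\neq v(u(Q))$. By Lemma \ref{good}, the places with $s(v)=0$ contribute nothing in the limit. Fix an integer $r$. The places with $s(v)>r$ have total weight at most $e_0/r$.

The places with $1\leq s(v)\leq r$ contribute to $\nu_P=\nu$ a measure carried by valuations with values in $\frac1{r!}\Z$, and hence by $\Omega'$. By Lemma \ref{determined}, those among them with
$$\big|v(u(P))+d^{-Nk}v(c_k)\big|\geq\tfrac12$$
have total weight at most $2rCd^{-k}$ in the limit. The same holds for $Q$. At the other places with $1\leq s(v)\leq r$, the integers $v(u(P))$ and $v(u(Q))$ differ by less than 1, so they are equal. Therefore
$$\rad\big(u(P)/u(Q)\big)\leq e_0/r+4rCd^{-k}.$$
Let $k\to\infty$, and then $r\to\infty$.
\qed

\section{Proof of Theorem \ref{inequality}}\label{proof}

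Fix $N$, $d$, $n$, and $c$, and suppose that the theorem fails. Then for each $i$ there is an example whose set $\Sigma_i$ of preperiodic marked points lies on no hypersurface of degree $i$, and for which
$$\gamma(V_i,\beta_i)<\tfrac1i\,h_{\min}(f_i)+c\,\hhat(R_i).$$
As $\hhat(R_i)\leq Ch_{\min}(f_i)$, we have $h_{\min}(f_i)>0$. Choose coordinates and rescale $\beta_i$ so that
\begin{equation}\label{normalized}
h(f_i)=1\qquad\mbox{and}\qquad h_{\min}(f_i)\geq\tfrac12 .
\end{equation}
We are now in the setting of \S\ref{setting}, with $\gamma(V_i,\beta_i)$ bounded. Proposition \ref{critical} gives $\hhat(R)=0$, and so $\gamma(V_i,\beta_i)\to0$. We will contradict \eqref{normalized}.

\subsection{A unit equation}

\begin{lemma}\label{unit equation}
Suppose that $b_1,\dots,b_m\in\K^*$ satisfy $\rad(b_j)=0$ and $\sum b_j=0$. Then $b_j/b_k\in\K_0$ for some $j\neq k$.
\end{lemma}

\proof
Let $E\subset\K$ consist of the elements represented by sequences in the fields $\C(b_{1,i},\dots,b_{m,i})$, and put $E_0=E\cap\K_0$. Among the $b_j$, choose $t_1,\dots,t_r$ forming a transcendence basis of these fields for almost all $i$. Put $\del_a=t_a\,\del/\del t_a$. Suppose $b\in E^*$ has $\rad(b)=0$. Apply Lemma \ref{forms} to the logarithmic differentials of $b,t_1,\dots,t_r$, with $T$ the union of their zeros and poles. It shows that $\del_ab/b\in E_0$.

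Take a nontrivial $E_0$-linear relation among the $b_j$ with as few terms as possible, and write it as $\sum g_j=0$. Each $g_j$ has radical zero. So
$$\sum_j\Big(\frac{\del_ag_j}{g_j}-\frac{\del_ag_1}{g_1}\Big)g_j=0$$
is a shorter $E_0$-linear relation, and it must be trivial. Thus $g_2/g_1$ is killed by every $\del_a$. It is represented by constants, and hence lies in $\K_0$.
\qed

\begin{prop}\label{constant}
For very general $P,Q\in\Sigma$, we have $u(P)/u(Q)\in\K_0$.
\end{prop}

\proof
For $\phi\in\K(x)^*$, define
$$\|\phi\|=\inf\big\{\hhat(a\phi^m)/m:\ a\in\K^*,\ m\geq1\big\}.$$
This is a homogeneous seminorm on the multiplicative group. It satisfies $\|\phi\circ f\|=\|\phi\|$, and $\|\Nm_k\phi\|\leq d^{Nk}\|\phi\|$ by \eqref{norm}. By Proposition \ref{equi}, it suffices to show that $\|u\|=0$.

Put $u_k=u\circ f^k$. Since $\Nm_k(u_k/u)=u^{d^{Nk}}/\Nm_ku$, Lemma \ref{mixing} gives
\begin{equation}\label{separated}
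\|u\|\leq\|u_k/u\|+Cd^{-k}.
\end{equation}

Let $G$ be the group generated by the $u_k$, and let $G_0$ be the subgroup on which the seminorm vanishes. We claim that $G/G_0$ has rank at most $N$. Any $\phi_0,\dots,\phi_N\in G$ are algebraically dependent over $\K$. So there is a finite set $I\subset\Z^{N+1}$, of size $m\geq2$, for which the monomials $\phi^\alpha$ with $\alpha\in I$ are linearly dependent. Choose $Q,P_1,\dots,P_m\in\Sigma$ in turn, each very general with respect to the earlier choices. Then
$$\det\big(\phi^\alpha(P_j)/\phi^\alpha(Q)\big)_{\alpha\in I,\ 1\leq j\leq m}=0.$$
By Proposition \ref{units}, applied to the iterates of these points, each term in the expansion of this determinant has radical zero. By Lemma \ref{unit equation}, two of the terms have ratio in $\K_0$. That is,
$$\prod_j\phi^{\alpha_j}(P_j)/\phi^{\alpha_j}(Q)\in\K_0$$
for some $\alpha_j\in I-I$ that are not all zero. Let $j$ be the last index with $\alpha_j\neq0$. Then $h(a\,\phi^{\alpha_j}(P_j))=0$, where $a$ belongs to a finite set determined by the earlier points. Proposition \ref{equi} gives $\|\phi^{\alpha_j}\|=0$, which proves the claim.

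The $u_k$ thus form a bounded sequence in the finite-dimensional seminormed space $(G/G_0)\otimes\R$. Along a Cauchy subsequence, $\|u_{k-j}/u\|=\|u_k/u_j\|$ becomes arbitrarily small while $k-j$ is arbitrarily large. By \eqref{separated}, $\|u\|=0$.
\qed

\subsection{Rigidity}
Let $\delta$ be a derivation of $\K$. For a form $\phi$, write $\phi^\delta$ for the result of applying $\delta$ to its coefficients. Put $J_k=J\circ F^k$. For $\theta\in\K$, let $\cE_\theta$ be the module of pairs $(b,\xi)$ satisfying
\begin{equation}\label{system}
b\,(J_k^\delta-\theta J_k)+dJ_k\cdot\xi=0\qquad\mbox{for all }k\geq0.
\end{equation}

\begin{prop}\label{rigidity}
If $\cE_\theta$ has an element with $b\neq0$, then $F^\delta=AF-DF\cdot AX$ for some matrix $A$.
\end{prop}

\proof
Take $\dot F=F^\delta$. By the chain rule, equation $k+1$ of \eqref{system} for $(b,\xi)$ is equation $k$, composed with $F$, for $\tau(b,\xi)$. So $\cE_\theta$ is invariant. By Lemma \ref{linear}, the set $\mathfrak a$ of matrices $A$ with $(1,AX)\in\cE_\theta$ is a nonempty affine space. Let $\cG$ be the module of vector fields $\xi$ with $(0,\xi)\in\cE_\theta$. For $A\in\mathfrak a$, the module $F^*\cE_\theta$ is the direct sum of $\cR\cdot(1,AF)$ and $F^*\cG$.

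We first show that the space $S$ of constant vectors in $\cG$ is zero. If $\xi\in S$, then $DF\cdot\xi$ lies in $F^*\cG$ and has entries of degree $d-1$. Only constant generators of $\cG$ contribute in this degree, so $DF\cdot\xi\in\cR\cdot S$. Choose linear coordinates $(X',X'')$ with $S=\{X''=0\}$, and write $F=(F',F'')$. Then $F''$ does not depend on $X'$, and
$$J=\det(\del F'/\del X')\,\det(\del F''/\del X'').$$
By \eqref{system} with $k=0$, the form $J$ does not depend on $X'$, so neither does the first factor. If $S\neq0$, this factor has positive degree, and it therefore vanishes on $S$. But its restriction to $S$ is the Jacobian of the finite map $F|_S$, which is nonzero. Hence $S=0$.

It follows that the elements of $F^*\cG$ with entries of degree $d$ have the form $A'F$ with $A'X\in\cG$. So there is an affine map $\sigma:\mathfrak a\to\mathfrak a$ such that
$$DF\cdot AX+F^\delta=\sigma(A)F.$$
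We need a fixed point of $\sigma$. It is enough to show that $DF\cdot A'X=A'F$ implies $A'=0$. Embed the coefficients of $F$ and $A'$ in $\C$. The equation gives $F(e^{zA'}X)=e^{zA'}F(X)$ for all $z\in\C$. Since $\|F(X)\|$ is comparable to $\|X\|^d$, we get $\|e^{zA'}\|^d\leq C\|e^{zA'}\|$. So $e^{zA'}$ is bounded, and $A'=0$ by Liouville's theorem.
\qed

\subsection{End of the proof}
Let $\delta$ be any derivation of $\K$ that vanishes on $\K_0$. By Proposition \ref{constant}, there is $\theta'\in\K$ such that $\delta\log u(f^k(P))=\theta'$ for all $k$ and all very general $P\in\Sigma$. Put $\theta=\theta'/(1-d)$. Lift $P$ to a vector $\tilde P$, and let $\lambda_k=\delta\log J_k(\tilde P)$. Then $\lambda_{k+1}-d\lambda_k=\theta'$, so
$$\lambda_k-\theta=d^k(\lambda_0-\theta).$$
As $\deg J_k=d^k\deg J$, Euler's identity shows that
$$b=1,\qquad\xi=\delta\tilde P-\frac{\lambda_0-\theta}{\deg J}\,\tilde P$$
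solves \eqref{system} at the point $\tilde P$. These points, with their multiples, are Zariski dense. So \eqref{system} has a solution with $b=1$ at the generic point, and we may clear denominators.

By Proposition \ref{rigidity}, $F^\delta$ is tangent to the conjugacy class of $F$. Hence $\delta$ kills the coordinates of $[f]$. This holds for every $\delta$, and $\K_0$ is algebraically closed in $\K$, so $[f]\in\M(\K_0)$. Lemma \ref{frame} now shows that $h_{\min}(f_i)\to0$. This contradicts \eqref{normalized} and proves Theorem \ref{inequality}.
\qed

\section{Hyperbolicity of the moduli spaces}

In this section we deduce the remaining statements of the Introduction. Fix an embedding of $\M$ in an affine space. The coordinates of $[f]$ are fixed rational functions of the coefficients of $f$, so
\begin{equation}\label{moduli height}
h([f])\leq Ch_{\min}(f).
\end{equation}

\subsection{Proof of Theorem \ref{main}}
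Choose $\eps$ and $D_0$ so that Theorem \ref{inequality} holds with $c=0$ for all $n\leq\dim\M$. We may take $V$ to be smooth and projective. There is a finite set of preperiodic marked points lying on no hypersurface of degree $D_0$. This is a rank condition, so it also holds at a general parameter.

Suppose that $V$ is uniruled. Restrict $f$ and these marked points to a rational curve through a general point, and normalize the curve. The restricted family is non-isotrivial, so it has $h_{\min}>0$ by \eqref{moduli height}. But $\gamma=0$ for $\P^1$, contradicting Theorem \ref{inequality}.

So $V$ is not uniruled, and its canonical class $K_V$ is pseudo-effective \cite{BDPP}. Campana and P\u aun proved that every torsion-free quotient of $\Omega^1_V$ then has pseudo-effective determinant \cite{CP}. Thus $\gamma(V,\beta)\leq K_V\cdot\beta$ for every movable $\beta$. Let $H$ be the class of the linear system, without fixed part, that defines the map from $V$ to $\M$. It satisfies $H\cdot\beta=h([f])$, and it is big because $f$ has maximal variation. By Theorem \ref{inequality} and \eqref{moduli height},
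$$\big(K_V-(\eps/C)H\big)\cdot\beta\geq0$$
for all movable $\beta$. So $K_V-(\eps/C)H$ is pseudo-effective, and $K_V$ is big.
\qed

\subsection{Proofs of Theorem \ref{moduli} and Corollary \ref{BL}}
We may assume that $D_0\geq N+1$. We first find $U$ and $m_0$ such that no invariant set of at least $m_0$ points, for a map in $U$, lies on a hypersurface of degree $D_0$. For $N=1$, take $U=\M$ and $m_0=D_0+1$.

For $N>1$ and a nonzero form $G$ of degree $D_0$, put
$$Z(f,G)=\{x:\ G(f^j(x))=0\mbox{ for all }j\geq0\}.$$
By Noetherianity in the space of triples $(f,G,x)$, a fixed finite number of these equations suffices. So the set of $f$ for which some $Z(f,G)$ is infinite is closed, and it is invariant under conjugation. Such a map has a periodic subvariety of dimension strictly between $0$ and $N$. Fakhruddin proved that a generic endomorphism has none \cite{Fakhruddin}. Let $U$ be the complement of this closed set in $\M$. Over $U$, the finite sets $Z(f,G)$ have bounded cardinality. Any invariant subset of $\{G=0\}$ lies in $Z(f,G)$, so we obtain $m_0$.

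Now let $V$ be a subvariety as in the theorem. At its generic point, the marked points lie on no hypersurface of degree $D_0$. They therefore include a projective frame. Making this the standard frame gives a family over a dense open subset of $V$. A map has only finitely many points of each preperiod and period, so the family has maximal variation. Theorem \ref{main} applies.

For the corollary, let $\cP$ be an $n$-cycle. A component of the Zariski closure of $\M[\cP](k)$ is geometrically irreducible and has dense $k$-points. If its dimension were positive, it would be of general type, contrary to the Bombieri--Lang conjecture. So $\M[\cP](k)$ is finite.
\qed

\subsection{Proof of Theorem \ref{brody}}
Let $N=1$. Ingram proved that $h([f])\leq C\hhat(R)+C'$ for all $f$ over $\overline\Q$ that are not flexible Latt\`es maps \cite{Ingram}. We need this for movable classes.

\begin{lemma}\label{ingram}
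There is $C=C(d)$ such that $h([f])\leq C\hhat(R)$ for every pair $(V,\beta)$ and every $f$ over $\C(V)$ that is not a flexible Latt\`es map.
\end{lemma}

\proof
Fix $\ell$. By Ingram's theorem and the usual estimate for canonical heights, the function
$$Cd^{-\ell}h(f^\ell_*R)+C''d^{-\ell}h(f)-h([f])$$
is bounded below on the non-Latt\`es maps over $\overline\Q$, with $C$ and $C''$ independent of $\ell$. It is a height for a divisor $\Theta$ on a projective model of the space of maps. So $\Theta$ has non-negative degree on every curve meeting the complement of the flexible Latt\`es locus. This holds first over $\overline\Q$, and then over $\C$ by specialization. By \cite{BDPP}, the pullback of $\Theta$ to a resolution of $V$ is pseudo-effective, and so is its pushforward to $V$. Intersecting with $\beta$ gives $h([f])\leq Ch_\ell(R)+C''d^{-\ell}h(f)$. Let $\ell\to\infty$.
\qed

\medskip
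Suppose that there are nonconstant entire curves for portraits of unbounded size. Place three of the marked points at $0,1,\infty$. We obtain maps $f_i$ with coefficients meromorphic on $\C$, and finite invariant sets $\Sigma_i$ of more than $i$ meromorphic points. Scale $F_i$ so that one coefficient is $1$. By Theorem \ref{moduli} and Picard's theorem, we may assume that the Zariski closure of each entire curve has dimension at least 2. Then $f_i$ is neither isotrivial nor a flexible Latt\`es map, and its coefficients are not all rational functions. The Nevanlinna characteristic $T(r)$ of its coefficient vector therefore satisfies $\log r=o(T(r))$.

Let $K_i$ be the field generated over $\C$ by the coefficients of $f_i$, the finite points of $\Sigma_i$, and the first derivatives of all these functions. Choose a smooth projective model $V_i$ on which these generators and the coefficient vector of $f_i$ define morphisms. There is a tautological holomorphic map $\C\to V_i$ with Zariski dense image. The points of $\Sigma_i$ are algebraic over the field of coefficients, so they have characteristic $O(T(r))$. By the lemma on the logarithmic derivative, there is a sequence $r\to\infty$ along which
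$$T(r,a')\leq2T(r,a)+o(T(r))$$
for every coefficient or finite marked point $a$. Along a subsequence, the limit
$$\beta_i\cdot E=\lim T_E(r)/T(r)$$
exists for every divisor $E$ on $V_i$, and it depends only on the numerical class of $E$. The class $\beta_i$ is movable by the First Main Theorem. For the resulting height, $h(f_i)=1$ and $h(a')\leq2h(a)$.

We are in the setting of \S\ref{setting}. Proposition \ref{distribution} applies, with $\dot F$ and $\dot P$ the derivatives along $\C$. If $\cF$ has rank 1, then it is generated by its section $(1,\xi)$, and invariance gives $\dot f=\xi\circ f-Df\cdot\xi$. So $[f_i]$ has derivative zero for almost all $i$, which is impossible. If $\cF$ has rank 2, then $R_\cF=R$ and $\hhat(R)=0$. Lemma \ref{ingram} gives $[f]\in\M(\K_0)$. Since $0,1,\infty\in\Sigma$, Lemma \ref{frame} gives $h(f)=0$, contradicting $h(f_i)=1$.
\qed

\subsection{A question}
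Theorem \ref{inequality} allows $c$ to be arbitrarily large. By Lemma \ref{ingram}, when $N=1$ and the flexible Latt\`es maps are excluded, $K_V$ therefore exceeds any given multiple of $H$ once the portrait is large enough. Our argument does not say how large.

\begin{question}
Can $m_0(1,d)$ be bounded explicitly? For quadratic rational maps, is the moduli space with a marked $n$-cycle of general type for every $n\geq6$?
\end{question}

\end{document}
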